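\documentclass[10pt]{article}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\def\J{\mathbf{J}}
\def\P{\mathcal{P}}
\def\Rb{\mathbb{R}}
\def\Cb{\mathbb{C}}
\def\Qb{\mathbb{Q}}
\def\F{\mathcal{F}}
\def\V{\mathcal{V}}
\def\X{\mathfrak{X}}
\def\kk{\mathfrak{k}}
\def\hh{\mathfrak{h}}
\def\gl{\mathfrak{gl}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}

\begin{document}

\title{On the geometry of reduced spaces that embed in no Poisson manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether a singular reduced space can be placed, near each of its
points, inside a smooth Poisson manifold, and the related question of whether
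a singular foliation comes locally from a Lie algebroid. We give two
counterexamples, valid with no bound on the dimension of the object sought:
(i) a Hamiltonian circle action on a Poisson manifold, which is a
cotangent-lifted action on an open dense set, whose reduced space at zero
momentum embeds in no Poisson manifold; (ii) a singular foliation of $\Rb^6$
with polynomial generators that is not induced by any Lie algebroid near the
origin. The second answers a question of Androulidakis and Zambon.
\end{abstract}

\section{Introduction}

The subject of this paper is the local structure of singular reduced spaces at
zero momentum. Such a space sits locally inside a Euclidean space, by invariant
theory, and it carries a Poisson bracket. One would like these two structures
to be compatible, that is, to find the reduced space inside a smooth Poisson
manifold. Every reduced Hamiltonian system would then be the restriction of an
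ordinary one to an invariant subset, and the tools of smooth Poisson geometry
would apply to it directly.

The reduced Poisson algebra for a non-free action was constructed by Arms,
Cushman and Gotay \cite{ACG}, and Sjamaar and Lerman \cite{SL} proved that the
reduced space is stratified by symplectic manifolds. For cotangent bundles,
Lerman, Montgomery and Sjamaar \cite{LMS} worked out many examples, and
Perlmutter, Rodr\'{\i}guez-Olmos and Sousa-Dias \cite{PRS} assembled the zero
momentum reduced space from cotangent bundles and coisotropic seams. The latter
paper closes by asking, among other things, for singular atlases adapted to
this geometry. The theory has since been extended to Hamiltonian actions on
Poisson manifolds by Fernandes, Ortega and Ratiu \cite{FOR}. Phase spaces in
which the tangent bundle is replaced by a Lie algebroid are studied by Marrero,
Padr\'on and Rodr\'{\i}guez-Olmos \cite{MPR} and, for $b^m$-cotangent bundles,
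by Brieva, Dancer and Miranda \cite{BDM}.

The problem of finding singular charts compatible with the bracket is usually
associated with the names of Cushman and Weinstein. Egilsson \cite{Eg} found
circle actions on $\Rb^6$ for which the bracket does not extend to the target
of the Hilbert map. Davis \cite{Da} and McMillan \cite{Mc} obtained further
lower bounds for the dimension of an ambient Poisson manifold. These results
leave open the possibility of a much larger ambient space, and this possibility
is real: McMillan embeds $\Rb^4/\mathbb{Z}_3$ in a Poisson structure on
$\Rb^{78}$. To our knowledge no reduced space was known for which all
dimensions are excluded.

The same difficulty appears in the theory of singular foliations \cite{AS}.
The image of the anchor of a Lie algebroid is a singular foliation, and
Androulidakis and Zambon \cite{AZ} asked whether every singular foliation is
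locally of this form. In mechanical terms, the question is whether a system of
first class constraints on $T^*M$, linear in the momenta, can always be made
into the momentum map of a Lie algebroid by adding redundant constraints.
Laurent-Gengoux, Lavau and Strobl \cite{LLS} showed that a Lie
$\infty$-algebroid exists under mild hypotheses, and found a class that
obstructs Lie algebroids of minimal rank. For arbitrary rank the question is
listed as open in \cite{LLR}.

\paragraph{The main results.}
Both problems have a negative answer, and for the same reason. Consider a Lie
algebroid that is transitive outside a set of codimension at least three. Its
isotropy algebra on the transitive part may be arbitrarily large, but the
characters of that algebra are always single valued
(Proposition~\ref{traces}). From this we deduce in Theorem~\ref{replica} a
restriction on the isotropy along the singular locus: whenever it contains a
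matrix, it also contains certain matrices built from the multivalued part of
the eigenvalues. The rank of the algebroid plays no role. The matrix
\begin{equation}\label{B}
B(t)=\begin{pmatrix}1&t\\1&1\end{pmatrix},
\end{equation}
with eigenvalues $1\pm\sqrt t$, spans a line that violates the restriction.

In Theorem~\ref{foliation} we use $B(t)$ to write down a singular foliation of
$\Rb^6$, with generators of degree at most two, which is not induced by any Lie
algebroid in any neighborhood of the origin. This settles the question of
Androulidakis and Zambon.

The restriction does not hold when the singular locus is a hypersurface, and
reduction can contract a hypersurface to a set of higher codimension. In
Theorem~\ref{reduced} we exploit this to obtain a polynomial Poisson structure
on $\Rb^{36}$ and a linear Hamiltonian circle action whose reduced space at
zero momentum has no Poisson embedding at the origin, of any dimension. The
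phase space is the dual of a Lie algebroid. On an open dense set it is a
cotangent bundle with a lifted action.

One limitation should be stated at once. This phase space is not symplectic
everywhere, and we do not settle the embedding problem for reductions of
symplectic manifolds. For the classical reduced cotangent bundles $T^*V/\Gamma$
we prove only a constraint on the possible ambient spaces
(Proposition~\ref{finite}).

Section 2 fixes the terminology, and Section 3 contains the algebraic core.
The two counterexamples occupy Sections 4 and 5. In Section 6 we show that a
familiar test case for the question of Androulidakis and Zambon is, in
contrast, induced by a Lie algebroid.

\section{Background and preliminaries}

Here we define the two kinds of realization whose existence is at issue. Our
obstruction only involves Taylor series, so we also introduce formal Lie
algebroids and list the algebraic results that will be quoted.

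\subsection{Reduced spaces and Poisson embeddings}

Let a compact Lie group $G$ act on a Poisson manifold $\P$, preserving the
bracket and with an equivariant momentum map $\J$. The reduced space at zero
momentum is $\P_0=\J^{-1}(0)/G$. Its smooth functions are the restrictions to
$\J^{-1}(0)$ of the invariant smooth functions on $\P$. Invariant Hamiltonians
conserve $\J$, so these restrictions form a Poisson algebra.

\begin{definition}
A \emph{Poisson embedding} of $\P_0$ at a point $x$ is a continuous map $\iota$
from a neighborhood of $x$ to a finite dimensional Poisson manifold $Q$, such
that $f\mapsto f\circ\iota$ is a surjective Poisson homomorphism from the germs
of smooth functions on $Q$ at $\iota(x)$ to the germs of smooth functions on
$\P_0$ at $x$.
\end{definition}

The same definition applies to $\P/G$, and a Poisson embedding of $\P/G$ at
$x\in\P_0$ restricts to one of $\P_0$.

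\subsection{Singular foliations and Lie algebroids}

A \emph{singular foliation} of a manifold is a locally finitely generated
module $\F$ of smooth vector fields that is closed under the Lie bracket.

\begin{definition}
The foliation $\F$ is \emph{induced by a Lie algebroid near} $x$ if there is a
Lie algebroid $A$ of finite rank over a neighborhood of $x$ whose anchor maps
the germs at $x$ of sections of $A$ onto the germs at $x$ of elements of $\F$.
\end{definition}

We shall use linear vector fields repeatedly. If $x$ is a row vector of
coordinates, or a matrix of coordinates, and $C$ is a square matrix, then
$\widehat C$ denotes the vector field with $\widehat C(x)=xC$. For constant
matrices $[\widehat C,\widehat{C'}]=\widehat{[C,C']}$. The matrix of
$\widehat C$, acting on the span of the entries of one row of $x$, is $C$
itself. We write $E_{jk}$ for the elementary $2\times2$ matrices.

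\subsection{Formal Lie algebroids}

Let $R$ be a ring of complex formal power series in finitely many variables,
$F$ its field of fractions, and $\X$ the free $R$-module generated by the
partial derivatives $\partial_i$. A \emph{formal Lie algebroid} is a free
$R$-module $E$ of finite rank, with a $\Cb$-bilinear Lie bracket and an
$R$-linear Lie homomorphism $\rho:E\to\X$ such that
$[e,fe']=f[e,e']+\rho(e)(f)\,e'$. An \emph{$E$-module} is a finitely generated
$R$-module $\V$ with $\Cb$-linear operators $\nabla_e$, depending $R$-linearly
on $e\in E$, such that
$$\nabla_e(fv)=f\nabla_ev+\rho(e)(f)\,v,\qquad
\nabla_{[e,e']}=[\nabla_e,\nabla_{e'}].$$
If $\V=R^r$ we speak of a \emph{representation} and write
$\nabla_e=\rho(e)+\alpha(e)$, where $\alpha:E\to\gl_r(R)$ is $R$-linear. A
smooth Lie algebroid with a representation gives a formal one by taking Taylor
series at a point and complexifying.

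The kernel $\kk$ of $\rho$ is a Lie algebra over $R$, and it is an $E$-module
under the bracket. It acts $R$-linearly on every $E$-module $\V$. The module
$\End_R\V$ is an $E$-module under commutators, and the action
$\kk\to\End_R\V$ is a morphism of $E$-modules. We use the same letter for a
module and for the associated sheaf on $\Spec R$.

\medskip
\noindent{\bf Results quoted from algebra:}
\begin{enumerate}
\item Let $S$ be a regular local ring, and let $U\subset\Spec S$ be open with
complement of codimension at least three. Then $\Gamma(U,\mathcal O)=S$ and
$H^1(U,\mathcal O)=0$. If a finitely generated module is locally free on $U$,
its sections over $U$ form its double dual, which is finitely generated. See
\cite[\S\S1.4, 3.5]{BH}.
\item A finitely generated $R$-module with an integrable connection has a basis
of horizontal elements \cite[Proposition 8.9]{Ka}.
\item Let $\hh$ be a Lie algebra of matrices over an algebraically closed field
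of characteristic zero, and let $H$ be the smallest algebraic group whose Lie
algebra $\overline\hh$ contains $\hh$. Then $H$ is connected and has the same
invariant subspaces as $\hh$. The algebra $\overline\hh$ is closed under taking
semisimple parts, and $[\overline\hh,\overline\hh]=[\hh,\hh]$. If
$\hh$ is spanned by $\mathrm{diag}(\lambda_i)$, then $H$ is a torus and
$\overline\hh$ consists of the matrices $\mathrm{diag}(\mu_i)$ whose entries
satisfy all the integer linear relations satisfied by the $\lambda_i$. See
\cite[\S\S4, 7]{Bo}.
\item In characteristic zero a connected linear algebraic group is the
semidirect product of a connected reductive subgroup and its unipotent radical.
The reductive subgroup can be chosen to contain any given torus \cite{Mo}.
\end{enumerate}

\section{Almost transitive Lie algebroids}

Throughout this section $E$ is a formal Lie algebroid that is \emph{almost
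transitive}. By this we mean that $\rho$ is surjective over an open set
$U\subset\Spec R$ whose complement has codimension at least three. We first
describe the $E$-modules over $U$. We then carry that information across the
complement of $U$ to obtain Theorem~\ref{replica}.

\subsection{Modules and their traces}

\begin{proposition}\label{flat}
Let $\V$ be an $E$-module.
\begin{itemize}
\item[a)] $\V$ is locally free on $U$.
\item[b)] If $\kk$ acts as zero on $\V$, then $\Gamma(U,\V)$ has an $R$-basis
annihilated by $E$. This basis trivializes $\V$ over $U$.
\end{itemize}
\end{proposition}

\begin{proof}
For {\it a}), choose a surjection $R^b\to\V$ with kernel $\mathcal K$. The
operator $\nabla_e$ lifts to an operator $\rho(e)+a$ on $R^b$, with $a$ a
matrix, which preserves $\mathcal K$. The induced operator on $\Lambda^jR^b$
has the same form and preserves the image of $\Lambda^j\mathcal K$. Hence the
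ideal generated by the coordinates of the elements of this image is stable
under $\rho(e)$. These ideals are the Fitting ideals of $\V$. At a prime
$\mathfrak q\in U$ their localizations are therefore stable under every
$\partial_i$. A nonzero power series has a derivative that is a unit, so each
localized Fitting ideal is $0$ or $R_{\mathfrak q}$. Thus $\V_{\mathfrak q}$ is
free.

For {\it b}), note that $E/\kk=\X$ as sheaves on $U$, so $\V|_U$ carries an
integrable connection. By {\it a}) and quoted result 1, $\Gamma(U,\V)$ is a
finitely generated $R$-module that restricts to $\V$ on $U$, and it inherits
the connection. Now apply quoted result 2.
\end{proof}

In a general family of Lie algebras the characters that occur in a
representation are multivalued functions of the parameters. The next
proposition says that almost transitivity rules this out.

\begin{proposition}\label{traces}
Let $\V$ be a torsion-free $E$-module, $\Omega\supset F$ an algebraically
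closed field, and $W$ a composition factor of $\V\otimes_R\Omega$ as a
representation of $\kk\otimes_R\Omega$. Then $\tr(\xi|W)\in R$ for every
$\xi\in\kk$.
\end{proposition}

\begin{proof}
Let $\mathcal A\subset\End_R\V$ be the associative unital $R$-algebra generated
by the image of $\kk$. It is an $E$-submodule, on which $E$ acts by
derivations. Taking traces on $\V\otimes F$, put
$$\mathcal N=\{a\in\mathcal A:\ \tr(ab)=0\ \text{ for all } b\in\mathcal A\}.$$
This ideal is $E$-stable, because $\tr[\nabla_e,a]=\rho(e)(\tr a)$. Since the
characteristic is zero, $\mathcal N\otimes F$ is the radical of
$\mathcal A\otimes F$. So $S=(\mathcal A/\mathcal N)\otimes F$ is a semisimple
$F$-algebra.

Let $\mathcal C$ be the center of the torsion-free algebra
$\mathcal A/\mathcal N$. It is an $E$-module, and $\mathcal C\otimes F$ is the
center of $S$. The elements of $\kk$ act on $\mathcal A$ by commutators with
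elements of $\mathcal A$, so they act as zero on $\mathcal C$. By
Proposition~\ref{flat} the $R$-algebra $\Gamma(U,\mathcal C)$ has a basis
annihilated by $E$. The structure constants in this basis, and the coordinates
of the identity, are annihilated by $\rho(E)$ and are therefore complex
numbers. Hence $\mathcal C\otimes F=C_0\otimes_\Cb F$ for a finite dimensional
commutative complex algebra $C_0$. This algebra is reduced, as it lies in the
center of $S$, so it is a product of copies of $\Cb$.

It follows that $S$ is a product of \emph{central} simple $F$-algebras $S_j$.
The factor $W$ is the simple module of one of the matrix algebras
$S_j\otimes_F\Omega$. So $\tr(\xi|W)$ is the reduced trace of the image of
$\xi$ in $S_j$, and it lies in $F$. It is also a sum of eigenvalues of an
endomorphism of the finitely generated module $\V$, so it is integral over $R$.
Since $R$ is integrally closed, it lies in $R$.
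\end{proof}

\subsection{The isotropy along the singular locus}

We now take $R=\Cb[[t,w_1,\dots,w_n]]$ with $n\geq3$, and we call the set $w=0$
the \emph{axis}. Let $K=\Cb((t))$, with algebraic closure $\overline K$.

Suppose that $\xi$ is a matrix over an algebraically closed field, and that
$\phi$ is an additive map to $\Qb$ defined on a group containing its
eigenvalues. We write $\phi(\xi)$ for the semisimple matrix that acts as the
scalar $\phi(\lambda)$ on the generalized $\lambda$-eigenspace of $\xi$. These
matrices are among the \emph{replicas} of $\xi$ in the sense of Chevalley
\cite{Ch}.

\begin{theorem}\label{replica}
Let $E$ be a formal Lie algebroid over $R$ whose anchor is surjective away from
the axis, and let $\rho+\alpha$ be a representation of $E$ on $R^r$. Let
$\mathfrak s\subset\gl_r(\overline K)$ be the $\overline K$-span of the
matrices $\alpha(\xi)|_{w=0}$ with $\xi\in\kk$. If $\zeta\in\kk$ and
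$B=\alpha(\zeta)|_{w=0}$, then
$$\phi(B)\in\mathfrak s$$
for every additive map $\phi:\overline K\to\Qb$ that vanishes on $K$.
\end{theorem}

The proof needs a lemma about a single Lie algebra. It is a consequence of the
classical theory of algebraic hulls, and we include it in the form that we use.

\begin{lemma}\label{hull}
Let $\hh\subset\gl(V)$ be a Lie algebra over an algebraically closed field of
characteristic zero, with $\dim V<\infty$. Let $\xi\in\hh$, and let $\psi$ be
an additive map from the group generated by the eigenvalues of $\xi$ to $\Qb$.
If $\psi(\tr(\xi|W))=0$ for every composition factor $W$ of $V$, then
$\psi(\xi)\in[\hh,\hh]$.
\end{lemma}

\begin{proof}
Let $H$ be as in quoted result 3 and put $D=\psi(\xi)$. The eigenvalues of $D$
satisfy every integer relation satisfied by those of $\xi$. So $D$ lies in the
Lie algebra of the torus in $H$ generated by the semisimple part of $\xi$. By
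quoted result 4 we can write $H=L\ltimes N$, with $L$ reductive, $N$ unipotent
and $D\in\mathfrak l$. Decompose $D=D_0+D_1$, where $D_0$ is central in
$\mathfrak l$ and $D_1\in[\mathfrak l,\mathfrak l]$.

A composition factor $W$ is irreducible for $H$, so $N$ acts trivially on it
and it is irreducible for $L$. Hence $D_0$ acts on $W$ as a scalar. This scalar
is zero, because
$$\tr(D_0|W)=\tr(D|W)=\psi(\tr(\xi|W))=0.$$
Thus $D_0$ is nilpotent. It is also semisimple, so $D_0=0$. We conclude that
$D\in[\mathfrak l,\mathfrak l]\subset[\overline\hh,\overline\hh]=[\hh,\hh]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{replica}]
Let $U$ be the complement of the axis. Consider the torsion-free $E$-module
$\V=R^r\oplus\kk$ and the action $\pi:\kk\to\End_R\V$. There is an exact
sequence of $E$-modules
\begin{equation}\label{seq}
0\longrightarrow\mathfrak z\longrightarrow\kk
\stackrel{\pi}{\longrightarrow}\End_R\V\longrightarrow\mathcal L
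\longrightarrow0 .
\end{equation}
By Proposition~\ref{flat} all its terms are locally free on $U$. The elements
of $\mathfrak z$ are central in $\kk$, so $\kk$ acts as zero on $\mathfrak z$.
By the same proposition $\mathfrak z$ is a trivial bundle over $U$.

\smallskip
{\it Step 1: an extension of $\phi(B)$ off the axis.}
Let $\chi$ be the characteristic polynomial of $\pi(\zeta)$ on $\V\otimes F$.
Its coefficients are integral over $R$, so they lie in $R$. Choose a finite
extension $K'\subset\overline K$ of $K$ over which $\chi|_{w=0}$ splits, and
set
$$R'=K'[[w_1,\dots,w_n]],\qquad U'=\Spec R'\setminus\{(w)\}.$$
The ring $K[[w]]$ is the completion of the localization of $R$ at $(w)$.
Therefore $R'$ contains $R$ and is flat over it. Also, $R'$ is a regular local
ring of dimension $n\ge3$, and $U'$ maps into $U$. The pullback of \eqref{seq}
to $U'$ is again an exact sequence of vector bundles.

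By Hensel's lemma $\chi=\prod_c\chi_c$ in $R'[X]$, where $c$ runs over the
distinct roots of $\chi|_{w=0}$ and the monic factor $\chi_c$ reduces to a
power of $X-c$. The factors are pairwise comaximal. So there is $f\in R'[X]$
with $f\equiv\phi(c)\pmod{\chi_c}$ for all $c$. Define
$$D=f(\pi(\zeta))\in(\End_R\V)\otimes_RR'.$$
On the summand $R'^{\,r}$ this operator is $f(\alpha(\zeta))$, and the
reduction of that matrix at $w=0$ is $\phi(B)$.

\smallskip
{\it Step 2: $D$ is generically in the image of $\pi$.}
Let $\Omega$ be an algebraic closure of the fraction field of $R'$, and let
$R''\subset\Omega$ be generated over $R'$ by the roots of $\chi$. Choose a
maximal ideal of $R''$ and denote reduction modulo it by a bar. Since $R''$ is
finite over $R'$, this ideal lies over $(w)$, and a root $\lambda$ of $\chi_c$
has $\bar\lambda=c$. Hence $\psi(\lambda)=\phi(\bar\lambda)$ defines an
additive map on the group generated by the roots of $\chi$. On
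$\V\otimes\Omega$ we have $D=\psi(\pi(\zeta))$.

Let $W$ be a composition factor of $\V\otimes\Omega$ under
$\hh=\pi(\kk)\otimes\Omega$. By Proposition~\ref{traces} the trace of $\zeta$
on $W$ lies in $R$, so its reduction lies in $\Cb[[t]]\subset K$. As $\phi$
vanishes on $K$, we obtain $\psi(\tr(\zeta|W))=0$. Lemma~\ref{hull} now gives
$D\in\hh$.

\smallskip
{\it Step 3: extension across the axis.}
By Step 2 the image of $D$ in $\mathcal L$ vanishes at the generic point of
$U'$. It then vanishes on all of $U'$, since $\mathcal L$ is locally free
there. So $D$ is locally in the image of $\pi$ on $U'$. The obstruction to a
global lift lies in $H^1(U',\mathfrak z)$, which is zero by quoted result 1
because $\mathfrak z$ is trivial. Thus $D=\pi(\eta)$ for a section $\eta$ of
$\kk$ over $U'$.

Since $E$ is free, $\Gamma(U',E)=E\otimes_RR'$. So $\eta$ is an element of
$E\otimes_RR'$ with $\rho(\eta)=0$, and by flatness $\eta\in\kk\otimes_RR'$.
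The identity $\alpha(\eta)=f(\alpha(\zeta))$ holds over $U'$, hence in
$\gl_r(R')$. Setting $w=0$ gives
$\phi(B)=\alpha(\eta)|_{w=0}\in\mathfrak s$.
\end{proof}

The following special case is all that the two counterexamples require.

\begin{corollary}\label{cor}
Let $R=\Cb[[t,w_1,w_2,w_3]]$ and let $B(t)$ be the matrix \eqref{B}. No formal
Lie algebroid $E$ over $R$ has a representation $\rho+\alpha$ on $R^2$ with the
three properties below.
\begin{itemize}
\item[i)] The anchor is surjective away from the axis.
\item[ii)] There is $\zeta\in E$ with $\rho(\zeta)=0$ and $\alpha(\zeta)=B(t)$.
\item[iii)] For every $e\in E$, the matrix $\alpha(e)|_{w=0}$ is a multiple of
$B(t)$ by an element of $\Cb[[t]]$.
\end{itemize}
\end{corollary}

\begin{proof}
As $\sqrt t\notin K$, there is a $\Qb$-linear map $\phi:\overline K\to\Qb$ that
vanishes on $K$ and has $\phi(\sqrt t)=1$. Then $\phi(1\pm\sqrt t)=\pm1$, so
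$\phi(B(t))$ is a nonzero matrix of trace zero. By {\it i}), {\it ii}) and
Theorem~\ref{replica} it belongs to $\mathfrak s$. By {\it iii}) it is then a
multiple of $B(t)$. This is impossible, since $\tr B(t)=2$.
\end{proof}

\section{A singular foliation with no Lie algebroid}

We now realize the data of Corollary~\ref{cor} by vector fields, letting the
matrices act on two additional coordinates.

\begin{theorem}\label{foliation}
On $\Rb^6$, with coordinates $(t,w_1,w_2,w_3,x,y)$, let $\F$ be the module
generated by
$$Z=(x+y)\,\partial_x+(tx+y)\,\partial_y$$
and by the vector fields
$$w_i\,\partial_t,\quad w_i\,\partial_{w_j},\quad w_i\,x\partial_x,\quad
w_i\,x\partial_y,\quad w_i\,y\partial_x,\quad w_i\,y\partial_y
\qquad(1\le i,j\le3).$$
Then $\F$ is a singular foliation, and it is not induced by a Lie algebroid
near the origin.
\end{theorem}

\begin{proof}
With respect to the row vector $(x,y)$ we have $Z=\widehat{B(t)}$. Let
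$\mathcal G$ be the module generated by $\partial_t$, the $\partial_{w_j}$ and
the $\widehat E_{jk}$. It is closed under brackets and contains $Z$. The
generators of $\F$ other than $Z$ generate $(w)\mathcal G$, and every element
of $\F$ preserves the ideal $(w)$. Hence $[\F,(w)\mathcal G]\subset
(w)\mathcal G$, and it follows that $\F$ is closed under brackets.

Suppose that a Lie algebroid $A$, with anchor $\rho_A$, induces $\F$ near the
origin. We work with germs at that point. Every element of $\F$ preserves the
ideal $I=(x,y)$ of the submanifold $N=\{x=y=0\}$. Therefore $A$ restricts to a
Lie algebroid over $N$. The operators $\rho_A(a)$ define a representation of
$A|_N$ on $I/I^2$, which is free over the functions on $N$ with basis $x,y$.
Taking Taylor series and complexifying, we get a formal Lie algebroid $E$ over
$\Cb[[t,w_1,w_2,w_3]]$ with a representation $\rho+\alpha$ of rank two.

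Each generator of $\F$ is the anchor of a section of $A$. The sections lying
over $w_i\partial_t$ and $w_i\partial_{w_j}$ show that $\rho(E)\supset(w)\X$,
which is property {\it i}) of Corollary~\ref{cor}. A section lying over $Z$
gives an element $\zeta$ as in {\it ii}). Finally, the anchor of any section of
$A$ has the form $gZ+Y$, with $g$ a function and $Y\in(w)\mathcal G$. Its
matrix on $I/I^2$ is congruent to $g|_N\,B(t)$ modulo $(w)$, which is
{\it iii}). This contradicts Corollary~\ref{cor}.
\end{proof}

\begin{rem}{\rm
Only Taylor series were used. The same vector fields therefore give a
counterexample in the real analytic, holomorphic and formal categories.}
\hfill$\blacktriangle$
\end{rem}

\section{Poisson embeddings of reduced spaces}

In this section we construct a Lie algebroid whose isotropy along a
hypersurface $u=0$ involves the matrix $B(t)$. This is allowed, because
Theorem~\ref{replica} says nothing in codimension one. A circle acts with
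invariants $w_i=uv_i$, so that passing to the quotient contracts the
hypersurface to the axis. We then show that a Poisson embedding of the reduced
space would produce the algebroid excluded by Corollary~\ref{cor}.

\subsection{The phase space and its momentum map}

Let $M=\Cb^9$, with complex coordinates $t,u,v_1,v_2,v_3$ and the four entries
of a $2\times2$ matrix $m$. Let $\widehat C$ act on $m$ as in Section 2, and
consider the holomorphic vector fields
\begin{gather*}
X_1=\sum_iv_i\partial_{v_i}-u\partial_u,\qquad X_2=u\,\partial_t,\qquad
X_{2+i}=u\,\partial_{v_i}\quad(i=1,2,3),\\
X_6=\widehat{B(t)},\qquad X_7=u\,\widehat E_{11},\qquad
X_8=u\,\widehat E_{12},\qquad X_9=u\,\widehat E_{22}.
\end{gather*}
They are linearly independent where $u\det m\neq0$, and they all vanish at the
origin. We have $[X_1,X_a]=k_aX_a$, where
$$(k_1,\dots,k_9)=(0,-1,-2,-2,-2,0,-1,-1,-1).$$
The other nonzero brackets are $[X_2,X_6]=X_8$ and those among
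$X_6,\dots,X_9$. The latter have the form $u\widehat C$, with $C$ a polynomial
matrix in $t$ and $u$. Since $B(t),E_{11},E_{12},E_{22}$ is a basis of
$\gl_2(\Cb[t])$, every such field is a polynomial combination of
$X_6,\dots,X_9$. Hence
$$[X_a,X_b]=\sum_cc_{ab}^c\,X_c$$
for unique polynomials $c_{ab}^c$.

The real vector fields $\sum_a(f_aX_a+\bar f_a\bar X_a)$, with
$f_a\in C^\infty(M,\Cb)$, form a free module of rank $18$ that is closed under
brackets. They are the sections of a Lie algebroid $A$ over $M$, of the kind
studied by Debord \cite{De}. We take as phase space
$$\P=A^*\cong\Rb^{36}$$
with its fiberwise linear Poisson structure. Explicitly, $\P$ has complex
coordinates $z$ and $\ell_1,\dots,\ell_9$, where $z$ stands for the nine
coordinates of $M$, and
\begin{equation}\label{bracket}
\{z,z'\}=0,\qquad\{\ell_a,z\}=X_a(z),\qquad
\{\ell_a,\ell_b\}=\sum_cc_{ab}^c\,\ell_c .
\end{equation}
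The conjugate coordinates satisfy the conjugate relations and commute with
$z$ and $\ell$.

Give $t$ and $m$ weight $0$, $u$ weight $-1$, each $v_i$ weight $1$, and
$\ell_a$ weight $k_a$. Then $\{\ell_1,\cdot\}$ multiplies each of these
coordinates by its weight. So the real function
$$\J=i\,(\ell_1-\bar\ell_1)$$
is a momentum map for the linear action of $S^1$ on $\P$ with these weights.
Over the open dense set $u\det m\neq0$ the anchor identifies $\P$ with the
cotangent bundle. There the action is the cotangent lift of
$(u,v)\mapsto(e^{-i\theta}u,e^{i\theta}v)$, and $\J$ is its usual momentum map.

\subsection{The reduced space at zero momentum}

\begin{theorem}\label{reduced}
The reduced space $\P_0=\J^{-1}(0)/S^1$ admits no Poisson embedding at the
image of the origin. Neither does the orbit space $\P/S^1$.
\end{theorem}

We first replace smooth functions by power series. Let
$\mathcal S=\Cb[[z,\ell]]$, with the bracket \eqref{bracket}, and let
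$\mathcal S_0$ be the Poisson subalgebra of series of weight zero. The element
$\ell_1$ is central in $\mathcal S_0$, so
$\mathcal B=\mathcal S_0/\ell_1\mathcal S_0$ is a Poisson algebra.

\begin{lemma}\label{formal}
If $\P_0$ has a Poisson embedding at the image of the origin, then there are a
formal power series ring $\mathcal T=\Cb[[y_1,\dots,y_d]]$ with a Poisson
bracket and a surjective Poisson homomorphism $\Psi:\mathcal T\to\mathcal B$.
\end{lemma}

\begin{proof}
Let $f$ be a complex valued invariant germ on $\P$ at the origin. Take its
Taylor series in $z,\ell,\bar z,\bar\ell$ and set $\bar z=\bar\ell=0$. The
result has weight zero, and we call its class in $\mathcal B$ by the name
$\Phi(f)$.

The ideal $(\bar z,\bar\ell)$ is a Poisson ideal, because the $X_a$ vanish at
the origin. So $\Phi$ preserves brackets. Since $\J$ is a real linear
coordinate, a germ that vanishes on $\J^{-1}(0)$ is a multiple of $\J$, and
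$\Phi$ sends it to zero. Thus $\Phi$ is defined on the complex valued germs of
smooth functions on $\P_0$. It is surjective: by Borel's lemma any series in
$\mathcal S_0$ is the Taylor series of a smooth function, and averaging that
function over $S^1$ does not change the series.

Compose $\Phi$ with the pullback by a Poisson embedding $\iota$ into $Q$. This
gives a surjective Poisson homomorphism from the complex valued germs on $Q$ at
$\iota(0)$ to $\mathcal B$. It sends germs vanishing at $\iota(0)$ to series
without constant term. A flat germ lies in every power of the maximal ideal, so
it is sent to zero. The homomorphism therefore factors through the ring
$\mathcal T$ of Taylor series on $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduced}]
It suffices to treat $\P_0$. Suppose that it has a Poisson embedding, and let
$\Psi:\mathcal T\to\mathcal B$ be as in Lemma~\ref{formal}. We shall use the
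conormal Lie algebroid of a coisotropic submanifold \cite{We}, in its formal
version.

Let $\mathfrak a\subset\mathcal S$ be the ideal generated by the $\ell_a$ and
the entries of $m$, and let $\mathfrak b$ be the ideal generated by $m_{11}$
and $m_{12}$. From \eqref{bracket},
\begin{equation}\label{ideals}
\{\mathfrak a,\mathfrak a\}\subset\mathfrak a,\qquad
\{\mathcal S,\mathfrak b\}\subset\mathfrak b .
\end{equation}
The weight zero part of $\mathcal S/\mathfrak a=\Cb[[t,u,v]]$ is
$$R=\Cb[[t,w_1,w_2,w_3]],\qquad w_i=uv_i .$$
The weight zero part of $\mathfrak b/\mathfrak a\mathfrak b$ is the free
$R$-module with basis $m_{11},m_{12}$, which we identify with $R^2$.

\smallskip
{\it The algebroid.}
Let $\mathcal I$ be the kernel of the composite surjection
$\mathcal T\to\mathcal B\to R$. Both $\mathcal T$ and $R$ are formal power
series rings, so $\mathcal I$ is generated by part of a coordinate system.
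Hence
$$E=\mathcal I/\mathcal I^2$$
is a free $R$-module of finite rank. The ideal $\mathcal I$ is the preimage
under $\Psi$ of $(\mathfrak a\cap\mathcal S_0)/\ell_1\mathcal S_0$. By
\eqref{ideals} it is closed under the bracket. So the bracket makes $E$ a
formal Lie algebroid, in which the anchor of $y\in\mathcal I$ is the derivation
$\{y,\cdot\}$ of $R=\mathcal T/\mathcal I$.

\smallskip
{\it The representation.}
For $f\in\mathfrak a$, the relations \eqref{ideals} show that $\{f,\cdot\}$
induces operators on $\mathcal S/\mathfrak a$ and on
$\mathfrak b/\mathfrak a\mathfrak b$. Denote both by $\delta_f$. The Leibniz
rule, \eqref{ideals} and the Jacobi identity give
$$\delta_{gf}=g\,\delta_f\quad(g\in\mathcal S),\qquad
\delta_{\{f,f'\}}=[\delta_f,\delta_{f'}].$$
Moreover $\delta_{m_{jk}}=0$, and $\delta_{\ell_a}$ is the operator induced by
$X_a$. If $f$ has weight zero then $\delta_f$ preserves the weight zero parts
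$R$ and $R^2$, and on these $\delta_{\ell_1}=0$.

Given $y\in\mathcal I$, choose $f\in\mathfrak a\cap\mathcal S_0$ representing
$\Psi(y)$. By what we have just said, the action of $\delta_f$ on $R$ and $R^2$
depends only on the class of $y$ in $E$. On $R$ it is the anchor, and on $R^2$
it defines a representation $\rho+\alpha$ of $E$. Since $\Psi$ is surjective,
every $f\in\mathfrak a\cap\mathcal S_0$ arises in this way.

\smallskip
{\it The contradiction.}
The weight zero elements $v_j\ell_2$ and $v_jv_k\ell_{2+i}$ act on $R$ as
$w_j\partial_t$ and $w_jw_k\partial_{w_i}$. So $\rho(E)\supset(w)^2\X$, which
gives property {\it i}) of Corollary~\ref{cor}. The element $\ell_6$ acts as
zero on $R$ and has matrix $B(t)$ on $R^2$, which gives {\it ii}).

A general $f\in\mathfrak a\cap\mathcal S_0$ acts as $\sum_ag_aX_a$, where
$g_a\in\Cb[[t,u,v]]$ has weight $-k_a$. Its matrix on $R^2$ is
$$g_6\,B(t)+ug_7\,E_{11}+ug_8\,E_{12}+ug_9\,E_{22}.$$
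Here $g_6\in R$. Each of the other three coefficients has weight zero and is
divisible by $u$, so it lies in the ideal $(w)$ of $R$. This gives {\it iii}),
and Corollary~\ref{cor} is contradicted.
\end{proof}

\subsection{Cotangent bundles reduced by a finite group}

For an ordinary cotangent bundle our methods do not exclude an embedding, but
they do restrict it. Recall that the \emph{transverse Lie algebra} of a Poisson
manifold $Q$ at a point is the conormal space of the symplectic leaf through
that point, with the bracket $[df,dg]=d\{f,g\}$. It is abelian at regular
points.

\begin{proposition}\label{finite}
Let $\Gamma\subset O(V)$ be a nontrivial finite group containing no
reflections, and let $\iota$ be a Poisson embedding of $T^*V/\Gamma$ into $Q$
at the origin. Then every neighborhood of the origin contains a free orbit $x$
such that the transverse Lie algebra of $Q$ at $\iota(x)$ is not nilpotent. In
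particular, $\iota$ cannot map the free orbits near the origin into the regular
part of $Q$.
\end{proposition}

\begin{proof}
Let $\sigma:T^*V\to Q$ be the Poisson map induced by $\iota$ near the origin.
The bundle $\sigma^*T^*Q$ is a Lie algebroid, with
$[\sigma^*df,\sigma^*dg]=\sigma^*d\{f,g\}$ and with anchor
$\sigma^*df\mapsto\{f\circ\sigma,\cdot\}$. Let $E$ be its formal version at the
origin. The image of the anchor contains the Hamiltonian vector fields of all
invariant polynomials. In the complexification of $T^*V$ these span the tangent
space at every point with trivial stabilizer. The remaining points have
codimension at least four, since $\Gamma$ has no reflections. So $E$ is almost
transitive, over a set $U$.

At a real point with trivial stabilizer near the origin, $\sigma$ is an
immersion, and the kernel of the anchor is the transverse Lie algebra of $Q$.
Suppose that all these algebras are nilpotent. Then any iterated bracket of
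$\dim Q+1$ smooth sections of the kernel vanishes on a dense set, and so
vanishes identically. By Cramer's rule the Taylor series of such sections span
$\kk\otimes F$. Hence $\kk$ is nilpotent.

The lower central series of $\kk$ is then a finite filtration by $E$-submodules
on whose quotients $\kk$ acts as zero. By Proposition~\ref{flat} these
quotients are trivial on $U$, so $H^1(U,\kk)=0$. Consequently
$E=\Gamma(U,E)\to\Gamma(U,\X)=\X$ is surjective. This is absurd, because the
Hamiltonian vector field of an invariant function takes a $\Gamma$-fixed value
at the origin.
\end{proof}

\section{An example}

The foliation $\F_k$ of $\Rb^n$, formed by the vector fields whose coefficients
lie in the $k$-th power of the ideal of the origin, is a natural test case for
the question of Androulidakis and Zambon (see \cite{LLR}). It is transitive
outside a point and, for $k\geq2$, its linear part is zero. We show that it is
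nevertheless induced by a Lie algebroid, for all $n$ and all $k\ge1$. Thus
vanishing to high order is not in itself an obstruction.

Let $A_0=\Rb^n\times\gl_n$ be the action algebroid of the linear vector fields.
Its sections are the matrix valued functions $C$, with anchor $\widehat C$ and
bracket
$$[C,C']_0=\widehat C(C')-\widehat{C'}(C)+CC'-C'C .$$
Let $\mathcal H$ be the space of homogeneous polynomials of degree $k-1$. The
Lie algebra $\gl_n$ acts on $\mathcal H\otimes\gl_n$ by
$$C\cdot(h\otimes D)=\widehat C(h)\otimes D+h\otimes CD .$$
This defines a representation $\nabla$ of $A_0$ on the trivial bundle $A$ with
fiber $\mathcal H\otimes\gl_n$. Let $p:A\to A_0$ be the bundle map
$p(h\otimes D)=hD$. One has $p(\nabla_Cs)=\widehat C(p(s))+C\,p(s)$, and
therefore
$$p\big(\nabla_{p(s)}s'-\nabla_{p(s')}s\big)=[p(s),p(s')]_0 .$$
In other words $p$ is an $\mathcal O$-operator in the sense of Kupershmidt
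\cite{Ku}: its graph is a subalgebroid of the semidirect product
$A_0\ltimes A$. Hence
$$[s,s']=\nabla_{p(s)}s'-\nabla_{p(s')}s,\qquad\rho(s)=\widehat{p(s)}$$
make $A$ a Lie algebroid. The image of its anchor is generated by the fields
$h\,x_i\partial_j$ with $h\in\mathcal H$, so it equals $\F_k$.

\section{Final Remarks}

We have seen that a Lie algebroid which is transitive outside codimension three
constrains its isotropy along the singular locus, whatever its rank, and that
reduction by a circle does not respect this constraint. Some questions remain.

The first is the embedding problem for reductions of symplectic manifolds, and
in particular for the spaces $T^*M/\!/G$ of \cite{PRS}. Our obstruction needs
a continuous family of leaves, parametrized by $t$, in the closure of a single
leaf. A symplectic quotient has locally finitely many leaves, so a negative
answer there would require another idea. For a finite group without
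reflections, Proposition~\ref{finite} shows that a positive answer would
require an ambient Poisson structure that is itself singular along the
principal stratum.

A second question concerns dimensions. We made no attempt to minimize them.
Codimension three is used only to obtain the vanishing of $H^1$, and we do not
know whether every singular foliation of the plane is locally induced by a Lie
algebroid.

Finally, the line spanned by $B(t)$ is not the Lie algebra of an algebraic
group for generic $t$, and this is what Theorem~\ref{replica} detects. It would
be interesting to know whether a polynomial singular foliation whose leaves and
linear isotropy algebras are all algebraic is always locally induced by a Lie
algebroid.

\end{document}
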